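\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\ws}{w_{=n}^{\ast}(\xi)}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{A lower bound in Wirsing's problem for every exact degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the exponent of approximation to a transcendental real number by real algebraic numbers of degree exactly $n\ge 3$ is at least $0.82n+0.15$. This improves a theorem of Schleischitz for $3\le n\le 7$, and the bounds of size $n/2+O(\sqrt n)$ for larger $n$. It also exceeds the bound $n/(2-\log 2)$ of Po\"els, in which the degree is not prescribed. The proof sharpens his generalized resultants and combines them with a quantitative form of Hilbert's irreducibility theorem.
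\end{abstract}

\maketitle

{\footnotesize
{\em Keywords}: Wirsing's problem, exact degree, successive minima, generalized resultants\\
Math Subject Classification 2020: 11J13, 11J82, 11R09}

\section{Introduction and main results}

\subsection{Wirsing's problem in exact degree}

Let $\xi$ be a transcendental real number. The height $H(P)$ of a polynomial is the largest modulus of its coefficients, and the height $H(\alpha)$ of an algebraic number is that of its minimal polynomial over $\mathbb{Z}$. Write $w_n^{\ast}(\xi)$ for the supremum of all $w$ such that infinitely many algebraic $\alpha$ of degree at most $n$ satisfy
\begin{equation}\label{eq:alp}
0<|\xi-\alpha|\le H(\alpha)^{-w-1}.
\end{equation}
Wirsing~\cite{wirsing} proved $w_n^{\ast}(\xi)\ge (n+1)/2$ and asked whether $w_n^{\ast}(\xi)\ge n$. Davenport and Schmidt~\cite{ds67} confirmed this for $n=2$. After work of Tsishchanka~\cite{tsi}, the factor $1/2$ was raised to $1/\sqrt3$ by Badziahin and Schleischitz~\cite{badsch}, and then to $1/(2-\log 2)=0.765\ldots$ by Po\"els~\cite{poels}. These arguments do not prescribe the degree of $\alpha$. We consider the version of the problem where it is prescribed.

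\begin{definition}
Denote by $\ws$ the supremum of all $w$ such that \eqref{eq:alp} holds for infinitely many real algebraic numbers $\alpha$ of degree exactly $n$.
\end{definition}

Clearly $w_n^{\ast}(\xi)\ge\ws$, and admitting non-real $\alpha$ can only increase $\ws$. Our main result is the following.

\begin{theorem}\label{main}
For every integer $n\ge3$ and every transcendental real number $\xi$ we have
\[
\ws\ge 0.82\,n+0.15 .
\]
Moreover $w_{=3}^{\ast}(\xi)\ge 2.64$ and $w_{=4}^{\ast}(\xi)\ge 3.47$.
\end{theorem}

For the quadratic case we refer to~\cite{moscj}. In higher degree, Bugeaud and Teuli\'e~\cite{buteu} adapted the transference method of Davenport and Schmidt~\cite{ds69}. With the estimates of Po\"els and Roy~\cite{pr}, it gives
\[
\ws\ge \frac n2+\frac{1-\log2}{2}\sqrt n+\frac13 .
\]
Schleischitz~\cite[Theorem~1.1]{source} obtained for $n\le7$ the better bound
\begin{equation}\label{eq:source}
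\ws\ge\frac{n+\sqrt{n^2+16n-8}}{4}.
\end{equation}
The table shows the values in this range, truncated to four decimals. Its last column is the larger of the bounds for $w_n^{\ast}(\xi)$ in~\cite{poels,tsi}. Theorem~\ref{main} exceeds both of these for every $n\ge4$.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$n$ & Theorem~\ref{main} & Schleischitz \eqref{eq:source} & Tsishchanka, Po\"els (degree $\le n$)\\ \hline
3 & 2.64 & 2.5 & 2.7304\\
4 & 3.47 & 3.1213 & 3.4508\\
5 & 4.25 & 3.7122 & 4.1389\\
6 & 5.07 & 4.2839 & 4.7630\\
7 & 5.89 & 4.8423 & 5.3563\\ \hline
\end{tabular}
\end{center}

\subsection{The method}

As in~\cite{source}, we reach exact degree through irreducible members of a pencil spanned by two coprime polynomials. We find them by a quantitative version of Hilbert's irreducibility theorem, which works for all $n$. The price is that a single polynomial with a root close to $\xi$ is of no use to us. We need a coprime pair that is just as small at $\xi$.

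From Po\"els~\cite{poels,poels2} we take the use of $n+1$ polynomials realizing successive minima, and of determinants formed from their multiples. Starting from a space spanned by some of them, we raise the degree step by step until all polynomials are generated. The resulting estimate is weakest when the codimension drops by only one in each step. In this situation we make two new observations.

First, if the derivative at $\xi$ is small on the whole space, then the determinant gains an extra factor (Lemma~\ref{det}). For the ordinary resultant this gain is present in Wirsing's work~\cite{wirsing}. Second, if the derivative is not small, then the polynomials of the space nearly share a root close to $\xi$. This root cannot be very close to $\xi$ (\S~\ref{case1}), and otherwise the space contains polynomials of unusually small height (\S~\ref{case2}). The outcome is Theorem~\ref{key}, from which we deduce Theorem~\ref{main} in \S~\ref{deduce}.

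\section{Auxiliary results}

Fix $n\ge 3$ and $\xi$. Implied constants may depend on both. Put $w=2.64$ if $n=3$, put $w=3.47$ if $n=4$, and put $w=0.82n+0.15$ if $n\ge5$. Until the end of \S~\ref{deduce} we assume, aiming at a contradiction, that
\begin{equation}\label{eq:ass}
\ws<w .
\end{equation}

We use the following case of~\cite[Theorem~1.1]{ps}. An earlier bound of this type is due to Walkowiak~\cite{walk}.

\begin{theorem}[Paredes, Sasyk]\label{hit}
Let $\Phi\in\mathbb{Z}[t,T]$ be irreducible over $\mathbb{Q}$, of degree between $1$ and $n$ in each variable, and of height at most $K\ge2$. For $L\ge1$, the number of integers $|\ell|\le L$ for which $\Phi(\ell,T)$ is not irreducible over $\mathbb{Q}$ is $\ll(\log K)^6L^{1/2}$.
\end{theorem}

Assumption \eqref{eq:ass} enters only through the next lemma.

\begin{lemma}\label{der}
Let $K$ be sufficiently large. Let $P,Q,R$ be integer polynomials of degree at most $n$ and height at most $K$, where $P,Q$ are coprime and of degree exactly $n$. Then
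\[
|R'(\xi)|\le K^{w+1}\eta,\qquad \eta=\max\{|P(\xi)|,|Q(\xi)|,|R(\xi)|,K^{-2w}\}.
\]
\end{lemma}

\begin{proof}
Suppose that this fails for arbitrarily large $K$. Note that for real $a,b$ and distinct integers $\ell_1,\ell_2$ of modulus at most $L$, we have $\max_i|a+\ell_ib|\ge|a|/(2L)$.

At least two of the polynomials $R+\ell Q$ with $0\le \ell\le n+1$ are coprime to $P$. One of them, say $\tilde R$, has $|\tilde R'(\xi)|\gg|R'(\xi)|$. Now $\tilde R+tP$ is irreducible in $\mathbb{Q}[t,T]$. By Theorem~\ref{hit} with $L=(\log K)^{13}$, at least two of the polynomials $\tilde R+\ell P$ with $|\ell|\le L$ are irreducible of degree $n$. One of them, say $F$, satisfies
\[
H(F)\le K^{1+o(1)},\qquad |F(\xi)|\le K^{o(1)}\eta,\qquad |F'(\xi)|\ge K^{w+1-o(1)}\eta\ge K^{1-w-o(1)}.
\]
Consider the interval around $\xi$ of radius $2|F(\xi)/F'(\xi)|\le K^{-w-1+o(1)}$. On it $F'$ varies by at most $K^{-w+o(1)}=o(|F'(\xi)|)$, so it contains a root $\alpha$ of $F$. This $\alpha$ is real of degree $n$, and $H(\alpha)\le K^{1+o(1)}$. As $K\to\infty$ we get $\ws\ge w$, contrary to \eqref{eq:ass}.
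\end{proof}

Next we choose the scales at which we work. The construction goes back to Wirsing~\cite{wirsing}; compare also~\cite[\S~4]{poels}.

\begin{lemma}\label{pair}
There are a real number $x$ with $n\le x\le n+(w-1)/2$ and a sequence of triples $(H,P,Q)$ with $H\to\infty$, such that the following holds.
\begin{itemize}
\item[(a)] $P,Q$ are coprime integer polynomials of degree exactly $n$ and height $\ll H$, and $|P(\xi)|\le|Q(\xi)|=H^{-x+o(1)}$.
\item[(b)] All non-zero integer polynomials $R$ of degree at most $n$ and height at most $H$ satisfy $|R(\xi)|\ge H^{-x-o(1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M$ denote the Mahler measure. For primitive irreducible $F$ of degree at most $n$ with $M(F)>1$, put $t(F)=-\log|F(\xi)|/\log M(F)$. The condition $M(F)>1$ excludes only finitely many $F$. If $t$ is unbounded, let $F$ run through a sequence with $t(F)\to\infty$ such that $t(F_1)\le t(F)$ whenever $M(F_1)\le M(F)$. Otherwise take a sequence with $M(F)\to\infty$ along which $t(F)$ tends to the upper limit of $t$, which is at least $1$. In both cases, factoring $R$ shows that
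\[
|R(\xi)|\ge|F(\xi)|M(F)^{-o(1)}
\]
for all non-zero integer $R$ of degree at most $n$ with $M(R)\le M(F)$.

Put $H=M(F)/(n+2)$, so that $H(R)\le H$ implies $M(R)<M(F)$. Among the polynomials in (b), let $\tilde F$ have the least modulus at $\xi$. It is not divisible by $F$. Multiply $F$ and $\tilde F$ by powers of $T-a$ and $T-\tilde a$, with suitable $a,\tilde a\in\{0,\ldots,n+1\}$, to get coprime polynomials of degree $n$. Call them $P,Q$, ordered so that $|P(\xi)|\le|Q(\xi)|=:\delta$. Then $|R(\xi)|\ge\delta H^{-o(1)}$ for all $R$ in (b), so $\delta\le H^{-n+o(1)}$ by Dirichlet's Theorem.

Let $\eta=\max\{\delta,H^{-2w}\}$. By Lemma~\ref{der} both $P'(\xi)$ and $Q'(\xi)$ are $\ll H^{w+1}\eta$. Writing the Sylvester determinant of $P,Q$ in Taylor coefficients at $\xi$, we get $1\ll\eta^2H^{w+2n-1}$. Since $3w>2n-1$, this forces $\eta=\delta$ for large $H$. It remains to pass to a subsequence on which $\log\delta/\log H$ converges.
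\end{proof}

\section{Spaces of polynomials small at $\xi$}

From now on polynomials and spaces depend on the member of the sequence in Lemma~\ref{pair}. For a real quantity $a$ depending on it, we call
\[
[a]=\lim\frac{\log|a|}{\log H}\in[-\infty,\infty]
\]
its exponent. We tacitly pass to subsequences, so that the finitely many limits in use exist and all dimensions are constant. Put
\[
q=x+1,\qquad \omega=n-w,\qquad g=x-n,\qquad y=x-w=g+\omega .
\]
Lemma~\ref{pair} gives $g\ge0$ and $0<y<w$. In particular $x<2w$. So by Lemma~\ref{der}, integer polynomials $R$ of degree at most $n$ with $[H(R)]\le1+e$, where $e\ge0$, satisfy
\begin{equation}\label{eq:der}
[R'(\xi)]\le(w+1)(1+e)+\max\{-x,[R(\xi)]\}.
\end{equation}

Let $\PP_N$ be the space of real polynomials of degree at most $N$; we only need $N\le2n$. Put $Z=T-\xi$. For $0\le b\le p$ define a Euclidean norm by
\[
\Big\Vert\sum_ia_iZ^i\Big\Vert_{p,b}^2=H^{2p}a_0^2+H^{2b}a_1^2+\sum_{i\ge2}a_i^2 .
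\]
For a subspace $V$ defined over $\mathbb{Q}$, let $h_{p,b}(V)$ be the exponent of the covolume of $V\cap\mathbb{Z}[T]$ in this norm. Thus $h_{p,b}(\PP_N)=p+b$ and $h_{p,b}(\{0\})=0$. Multiplication by $T-a$, for a bounded integer $a$, changes these norms only by bounded factors. Hence $h_{p,b}((T-a)V)=h_{p,b}(V)$.

For $V\subseteq\PP_N$ put
\[
V^+=V+TV\subseteq\PP_{N+1},\qquad V^-=\{R\in V: TR\in V\}\subseteq\PP_{N-1}.
\]
Since $V\cap TV=TV^-$, we have
\begin{equation}\label{eq:conc}
\dim V^++\dim V^-=2\dim V,\qquad h_{p,b}(V^+)+h_{p,b}(V^-)\le2h_{p,b}(V).
\end{equation}
The second relation is the usual inequality for the covolumes of a sum and an intersection, see~\cite[Chapter~I, Lemma~8A]{schmidt}. It holds for any Euclidean norm, as one sees by projecting orthogonally to the intersection.

Call $V\subseteq\PP_N$, with $N\ge n$, \emph{admissible} if it is defined over $\mathbb{Q}$ and contains $P\PP_{N-n}+Q\PP_{N-n}$. Then $V^+$ is admissible as well. We call $\dim V^+-\dim V$ the \emph{growth} of $V$.

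\begin{lemma}\label{bez}
Let $V\ne\PP_N$ be admissible. For all but at most $n-1$ integers $a$, the polynomials $P,Q$ are linearly independent modulo $(T-a)V$. In particular $V$ has growth at least two.
\end{lemma}

\begin{proof}
If they are dependent, evaluation at $a$ shows that $V$ contains
\[
\frac{Q(a)P(T)-P(a)Q(T)}{T-a}=\sum_{0\le i,k<n}b_{ik}T^ia^k .
\]
The B\'ezout matrix $(b_{ik})$ is invertible because $P,Q$ are coprime. So $n$ such values of $a$ would give $V\supseteq\PP_{n-1}+P\PP_{N-n}=\PP_N$.
\end{proof}

By Lemma~\ref{pair}, every non-zero integer $R\in\PP_n$ has $[\Vert R\Vert_{q,0}]\ge1$, with equality for $P$ and $Q$. Write $1+e_i$ for the exponents of the successive minima of $\PP_n\cap\mathbb{Z}[T]$ in this norm, in decreasing order. By Minkowski's second theorem,
\begin{equation}\label{eq:sum}
e_0\ge e_1\ge\cdots\ge e_{n-1}=e_n=0,\qquad e_0+\cdots+e_n=g .
\end{equation}
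Choose linearly independent integer polynomials $R_0,\ldots,R_n\in\PP_n$ with $[\Vert R_i\Vert_{q,0}]\le1+e_i$, where $R_{n-1}=P$ and $R_n=Q$. Subtracting from $R_i$ an integer multiple of $Q$, with a factor of exponent at most $e_i$, we may assume $|R_i(\xi)|\le|Q(\xi)|$. Then \eqref{eq:der} gives
\begin{equation}\label{eq:Ri}
[\Vert R_i\Vert_{q,b}]\le1+e_i\qquad\text{whenever } 0\le b\le y-we_i .
\end{equation}

The next theorem yields lower bounds for the $e_i$ that will contradict \eqref{eq:sum}.

\begin{theorem}\label{key}
Let $0\le\kappa\le n-1$ be an integer, and let $v,S$ be real numbers with
\[
e_\kappa\le v\le\min\{1/2,\,y/w\},\qquad S\le e_0+\cdots+e_{\kappa-1}.
\]
Put $Y=2(S+y-wv)-\kappa$. Then $Y\le\kappa$, and at least one of the following holds.
\begin{itemize}
\item[(i)] $Y\le g$.
\item[(ii)] $Y\le\frac43\kappa v$.
\item[(iii)] For some integer $c$ with $1\le c\le\kappa$, $c\ne\kappa-1$ and $c<n/2$, we have
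\[
(n-c)(Y-c)+2c(\omega+S)-n(\kappa-c)v\le0 .
\]
\end{itemize}
If $\kappa=n-1$, then {\upshape(i)} holds.
\end{theorem}

The bound $Y\le\kappa$ is essentially the generalized resultant inequality of Po\"els~\cite[\S~5]{poels}. The improvement comes from (i)--(iii).

\section{Proof of Theorem~\ref{key}}

\subsection{Raising the degree}

Put $b=y-wv$, so that $0\le b<w$. For a subspace $V\subseteq\PP_N$ defined over $\mathbb{Q}$ let
\[
G(V)=q+b-h_{q,b}(V)-\codim V .
\]
Thus $G(\PP_N)=0$. Let $V_0\subseteq\PP_n$ be the span of $R_\kappa,\ldots,R_n$, and let $V_{i+1}=V_i^+$. All these spaces are admissible. The codimension of $V_0$ is $\kappa$. From \eqref{eq:sum}, \eqref{eq:Ri} and Hadamard's inequality we get $G(V_0)\ge S+b$.

Suppose that $V_i\ne\PP_{n+i}$ has growth $d$. By Lemma~\ref{bez}, the space $V_{i+1}$ is spanned by some $(T-a)V_i$ with $0\le a<n$, by $P$ and $Q$, and by $d-2$ polynomials $T^kR_l$ with $l\ge\kappa$. Hence
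\[
h_{q,b}(V_{i+1})\le h_{q,b}(V_i)+2+(d-2)(1+v).
\]
The codimension drops by $d-1\ge1$, so
\begin{equation}\label{eq:step}
G(V_i)-G(V_{i+1})\le1+(d-2)v\le d-1 .
\end{equation}
Summing until the codimension is zero gives $S+b\le\kappa$, that is $Y\le\kappa$.

Let $j$ be the first index for which $U=V_j$ equals $\PP_{n+j}$ or has growth two. Put $c=\codim U$ and write $\kappa=c+j+j'$. The first $j$ steps have $d\ge3$, so $j'\ge j$ and $c\ne\kappa-1$. By \eqref{eq:step},
\begin{equation}\label{eq:VU}
S+b\le G(U)+j+j'v .
\end{equation}
If $c=0$, then $Y\le j-j'+2j'v\le\kappa v$, and (ii) holds. So we assume $c\ge1$. Note that for $\kappa=n-1$ the space $V_0$ is spanned by $P,Q$, whence $j=0$ and $c=n-1$.

\subsection{Spaces of growth two}

Abbreviate $h=h_{b,0}$, and give $U$ the Euclidean norm $\Vert\cdot\Vert_{b,0}$. Define $z$ by
\[
h(U)-h(U^-)=2-z .
\]
Consider the linear forms $\ell_0(R)=R(\xi)$ and $\ell_1(R)=R'(\xi)$ on $U$, and put
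\[
A=-[\Vert\ell_0\Vert],\qquad B_1=-[\Vert\ell_1\Vert],\qquad D=-[\Vert\ell_0\wedge\ell_1\Vert].
\]
Then $A\ge b$ and $B_1\ge0$. Also $A\le q$, since $Q\in U$. Let
\[
B=\min\{B_1,A-b\}\ge0,\qquad \mu=\min\{A+b,\;q+B_1,\;D\}.
\]
The form $\Vert\cdot\Vert_{q,b}^2$ agrees up to bounded factors with $\Vert\cdot\Vert_{b,0}^2+H^{2q}\ell_0^2+H^{2b}\ell_1^2$. In an orthonormal basis of $U$, the latter has determinant
\[
1+H^{2q}\Vert\ell_0\Vert^2+H^{2b}\Vert\ell_1\Vert^2+H^{2q+2b}\Vert\ell_0\wedge\ell_1\Vert^2 .
\]
Therefore
\begin{equation}\label{eq:GU}
h_{q,b}(U)=h(U)+q+b-\mu,\qquad G(U)=\mu-h(U)-c .
\end{equation}

\begin{lemma}\label{det}
We have $G(U)+B\le c(1-z)$.
\end{lemma}

\begin{proof}
Let $F_1,F_2$ complete a basis of $U^-\cap\mathbb{Z}[T]$ to a basis of $U\cap\mathbb{Z}[T]$. For $i\ge1$ we have $T^iU^-\subseteq V_{j+i-1}$, so $V_{j+i}$ is spanned by $V_{j+i-1}$, $T^iF_1$ and $T^iF_2$. By Lemma~\ref{bez} we have $V_{j+c}=\PP_{n+j+c}$, which has dimension $\dim U+2c$. So a basis of $U\cap\mathbb{Z}[T]$, together with $T^iF_1,T^iF_2$ for $1\le i\le c$, has a non-zero integer determinant.

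This determinant does not change if we replace $T^iF_k$ by $Z^i$ times the component of $F_k$ orthogonal to $U^-$, because the difference lies in $V_{j+i-1}$. Let $u_1,u_2\in U$ be orthonormal and orthogonal to $U^-$. Let $\Delta$ be the determinant whose columns are the Taylor coefficients at $\xi$ of an orthonormal basis of $U$ and of $Z^iu_1,Z^iu_2$ for $1\le i\le c$. We have shown that
\[
[\Delta]+h(U)+c(2-z)\ge0 .
\]
By \eqref{eq:GU} it remains to prove $[\Delta]\le-\mu-B$.

Suppose first that $A=b$, so $B=0$. We have $\Vert Z^iu_k\Vert_{q,b}\le\Vert u_k\Vert_{b,0}=1$ for $i\ge1$. Hadamard's inequality in the norm $\Vert\cdot\Vert_{q,b}$ and \eqref{eq:GU} give $[\Delta]+q+b\le q+b-\mu$, as required.

Now let $A>b$. Then $\Vert\cdot\Vert_{b,0}$ and $\Vert\cdot\Vert_{0,0}$ agree on $U$ up to bounded factors. Choose the orthonormal basis of $U$ to consist of a basis of $ZU^-$ and two more vectors $f_1,f_2$. Each column other than $f_1,f_2$ is then of the form $Zf$, where $f\in U^-$ or $f=Z^{i-1}u_k$. In either case
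\[
\Vert f\Vert_{0,0}\le1,\qquad [f(\xi)]\le-A,\qquad [f'(\xi)]\le-B .
\]
Expand $\Delta$ along its first two rows. The minor belonging to $f_1,f_2$ has exponent at most $-D$. The first row of its cofactor consists of the numbers $f'(\xi)$, so this term has exponent at most $-D-B$. Every other minor is zero or of the form $\pm f_k(\xi)f(\xi)$, and so has exponent at most $-2A$. Since $\mu+B\le D+B$ and $\mu+B\le(A+b)+(A-b)=2A$, the claim follows.
\end{proof}

We now return to degree $n$. Put
\[
\Gamma=G(U)+j(1-z)-B .
\]

\begin{lemma}\label{down}
We have $z\ge0$, and there is a subspace $W\subseteq U\cap\PP_n$, defined over $\mathbb{Q}$ and of dimension $k=n+1-c-j$, such that
\[
k-(k-1)z\le h(W)\le\mu-B-c-j-\Gamma .
\]
\end{lemma}

\begin{proof}
Put $U_0=U$ and $U_{i+1}=U_i^-$. For $i\le j$, the space $U_i\subseteq\PP_{n+j-i}$ contains $V_{j-i}$ and is thus admissible. Suppose that $i<j$ and that $U_i$ has growth two and codimension $c+i$. By \eqref{eq:conc}, the space $U_{i+1}$ has dimension $\dim U_i-2$ and codimension $c+i+1$. Since $U_{i+1}^+\subseteq U_i$, Lemma~\ref{bez} shows that $U_{i+1}^+=U_i$, so $U_{i+1}$ has growth two.

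By induction $W=U_j$ has dimension $k$ and growth two. By \eqref{eq:conc}, the differences $h(U_i)-h(U_{i+1})$ are non-decreasing for $0\le i\le j$. Hence
\[
h(W)\le h(U)-j(2-z),\qquad h(W)-h(W^-)\ge2-z .
\]
The first inequality and \eqref{eq:GU} give the upper bound of the lemma.

Let $F_1,\ldots,F_k$ realize the successive minima of $W\cap\mathbb{Z}[T]$ for $\Vert\cdot\Vert_{b,0}$, with exponents $\nu_1\le\cdots\le\nu_k$. As $P\in W$, we have $\nu_1\le1$. By Lemma~\ref{bez} there is an integer $0\le a\le 2n$ such that $F_1(a)\ne0$ and $P,Q$ are independent modulo $(T-a)W$. Then $F_1$ is non-zero in the plane $W/(T-a)W^-$. It forms a basis of this plane with one of $P,Q$, and also with one of $F_2,\ldots,F_k$. Therefore
\[
2-z\le h(W)-h(W^-)\le\nu_1+\min\{1,\nu_k\}.
\]
This gives $z\ge0$, $\nu_1\ge1-z$ and $\nu_1+\nu_k\ge2-z$. By Minkowski's second theorem,
\[
h(W)=\nu_1+\cdots+\nu_k\ge(k-2)(1-z)+2-z=k-(k-1)z.\qedhere
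\]
\end{proof}

Combining \eqref{eq:VU} with Lemma~\ref{det} and with the definition of $\Gamma$, we get
\begin{align}
S+b&\le j+j'v+c(1-z)-B,\label{eq:a}\\
S+b&\le j'v+jz+B+\Gamma.\label{eq:b}
\end{align}
Their sum reads
\begin{equation}\label{eq:c}
Y\le\Gamma+(j-c)z-j'(1-2v).
\end{equation}
We distinguish two cases in order to bound $\Gamma$.

\subsection{Case 1: $A-B>w+1$}\label{case1}

Since $b<w$, we have $B=B_1$. On $U$ write $\ell_0=\vartheta\ell_1+\ell$, with $\ell$ orthogonal to $\ell_1$. Then
\[
[\vartheta]\le B-A<-w-1,\qquad[\Vert\ell\Vert]=B-D .
\]
Equip $W$ with the norm $(\Vert\cdot\Vert_{b,0}^2+H^{2q}\ell^2)^{1/2}$. By Lemma~\ref{down} and $\mu\le\min\{q+B,D\}$, the covolume of $W\cap\mathbb{Z}[T]$ has exponent at most
\[
h(W)+\max\{0,q+B-D\}\le q-c-j-\Gamma=k+g-\Gamma .
\]
Suppose that $\Gamma>g$. Minkowski's first theorem then gives a non-zero integer polynomial $F\in W$ with $[H(F)]<1$ and $[\ell(F)]<-x$. Lemma~\ref{pair}(b) yields $[F(\xi)]\ge-x$, and then \eqref{eq:der} yields $[F'(\xi)]\le w+1+[F(\xi)]$. So in $F(\xi)=\vartheta F'(\xi)+\ell(F)$ both summands have smaller exponent than the sum, which is absurd. Hence $\Gamma\le g$.

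By \eqref{eq:c} and $j'\ge j$, claim (i) holds unless $c<j$ and $z>1-2v$. In particular it holds if $\kappa=n-1$. If $c<j$ and $z>1-2v$, then $c<\kappa/3$, and \eqref{eq:a} gives
\[
Y\le(\kappa-c)v+c(1-2z)\le\kappa v+c(3v-1)\le\kappa v+cv\le\tfrac43\kappa v .
\]
This is (ii).

\subsection{Case 2: $A-B\le w+1$}\label{case2}

Now $\mu-B\le w+1+b$, so Lemma~\ref{down} gives
\begin{equation}\label{eq:Gam}
\Gamma\le b-\omega+(n-c-j)z .
\end{equation}
If $c\ge n/2$, then \eqref{eq:c} yields $Y\le b-\omega+(n-2c)z\le g$, which is (i). This covers $\kappa=n-1$.

If $c<n/2$, put $\rho=c/(n-c)<1$. By \eqref{eq:b} and \eqref{eq:Gam},
\[
cz+B\ge\rho\big((n-c)z+B\big)\ge\rho(\omega+S-j'v).
\]
Insert this in \eqref{eq:a}. Using $j\le j'$ and $(1+\rho)v\le1$, we obtain
\[
Y-c+2\rho(\omega+S)\le j-j'+2(1+\rho)j'v\le(1+\rho)(\kappa-c)v .
\]
Multiplication by $n-c$ gives (iii). Theorem~\ref{key} is proved.

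\section{Proof of Theorem~\ref{main}}\label{deduce}

\subsection{A recursion for the minima}

For all $n\ge3$ we have $w\ge0.82n$ and $0.18n-0.19\le\omega\le0.18n$. Theorem~\ref{key} with $\kappa=n-1$, $v=0$ and $S=g$ gives
\begin{equation}\label{eq:gmax}
3g+2\omega\le n-1 .
\end{equation}
It follows that $g<0.22n$ and $u:=y/w<1/2$. Put
\[
v_i=\min\{e_i,u\},\qquad S_\kappa=v_0+\cdots+v_{\kappa-1}.
\]
By \eqref{eq:sum} we have $S_\kappa\le g$ for all $\kappa\le n$. Finally let $\gamma_3=0.43$, $\gamma_4=0.51$ and $\gamma_n=n/8+0.1$ for $n\ge5$, and write $t_+=\max\{t,0\}$.

\begin{lemma}\label{rec}
With $\gamma=\max\{g,\gamma_n\}$ we have
\begin{equation}\label{eq:rec}
2(S_\kappa+y-wv_\kappa)\le\kappa+\gamma-(\gamma-\kappa)_+,\qquad 0\le\kappa\le n-1 .
\end{equation}
\end{lemma}

\begin{proof}
By continuity it suffices to prove \eqref{eq:rec} for each $\gamma$ with $\max\{g,\gamma_n\}<\gamma\le0.22n$. Suppose it fails, and take the least such $\kappa$. Then $v_\kappa=e_\kappa$, as otherwise the left side equals $2\kappa u\le\kappa$. By Theorem~\ref{key} the left side is at most $2\kappa$, so $\kappa>\gamma$. In particular \eqref{eq:rec} holds for the index $0$, which means $v_0=u$.

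Put $S=S_\kappa$. The quantity $Y=2(S+y-wv)-\kappa$ exceeds $\gamma$ at $v=v_\kappa$. By minimality of $\kappa$ it is at most $\gamma+2v_{\kappa-1}-1<\gamma$ at $v=v_{\kappa-1}$. Choose $v$ in between with
\begin{equation}\label{eq:Y}
2(S+y-wv)=\kappa+\gamma .
\end{equation}
We show that all three alternatives of Theorem~\ref{key} fail for $Y=\gamma$. For (i) this is clear.

From \eqref{eq:Y} and $S\le g<\gamma$ we get $2wv\le2\omega+3\gamma-\kappa$. Hence
\begin{equation}\label{eq:kv}
\kappa v\le\frac{(2\omega+3\gamma)^2}{8w}<\frac34\gamma,
\end{equation}
because $(0.36+3t)^2<4.92t$ for $1/8\le t\le0.22$. So (ii) fails. We may also assume $\kappa\le n-2$, as (i) fails.

It remains to show that
\[
f=(n-c)(\gamma-c)+2c(\omega+S)-n(\kappa-c)v
\]
is positive for all $c$ as in (iii). If $n\le4$, the only possibility is $\kappa=c=1$. Then $S=u$, and $wu=g+\omega\ge u+\omega$ gives $u\ge\omega/(w-1)$. Thus $f>-1.14+2(0.36+0.219)>0$ for $n=3$, and $f>-1.47+2(0.53+0.214)>0$ for $n=4$.

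Let $n\ge5$. Subtracting \eqref{eq:rec} for an index $i<\kappa$ from \eqref{eq:Y} gives
\[
2(S-S_i)+2w(v_i-v)\ge\kappa-i+(\gamma-i)_+ .
\]
We sum this over $0\le i<\kappa$. As the $v_i$ are non-increasing, $\sum(S-S_i)=\sum(i+1)v_i\le(\kappa+1)S/2$. Also $\sum(\gamma-i)_+\ge\gamma(\gamma+1)/2$. Hence
\[
2S(2w+\kappa+1)\ge4w\kappa v+\kappa(\kappa+1)+\gamma(\gamma+1).
\]
Put $N=n+1/2$ and $t=(\kappa+1/2)/N$. Then
\[
\frac{\kappa(\kappa+1)+\gamma(\gamma+1)}{2w+\kappa+1}\ge N\,\frac{t^2+1/64}{1.64+t}\ge N(0.29t-0.033),
\]
where the last step holds because $0.71t^2-0.4426t+0.069745$ has negative discriminant. Since $4w/(2w+n)\ge1.24$, we obtain $2S\ge1.24\kappa v+0.29\kappa-0.033n+0.12$. With $2\omega=0.36n-0.3$ this yields
\[
f\ge(n-c)(\gamma-c)+c(0.327n+0.29\kappa-0.18)+v\big(1.24c\kappa-n(\kappa-c)\big).
\]
The right side is affine in $v$. By \eqref{eq:kv} it suffices to check that it is positive at $v=0$ and at $v=3\gamma/(4\kappa)$.

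At $v=0$, using $\kappa\ge c$ and $\gamma\ge\gamma_n$, it is at least
\[
1.29c^2-(0.798n+0.28)c+n^2/8+0.1n .
\]
This quadratic in $c$ has negative discriminant, so it is positive. At $v=3\gamma/(4\kappa)$ the right side equals $c$ times
\[
\Big(\frac{\gamma n}{4c}+c\Big)+\Big(\frac{3\gamma n}{4\kappa}+0.29\kappa\Big)-0.07\gamma-0.673n-0.18 .
\]
The two brackets add up to at least $1.93\sqrt{\gamma n}$. The function $1.93\sqrt{\gamma n}-0.07\gamma$ increases for $\gamma\le n$, and $\sqrt{\gamma_nn}\ge0.3535n+0.13$. So this function is at least $0.6735n+0.24$, and the last display is positive.
\end{proof}

From now on $\gamma=\max\{g,\gamma_n\}$. With $r=1+1/w$, we can write \eqref{eq:rec} as
\begin{equation}\label{eq:S}
S_{\kappa+1}\ge rS_\kappa+\frac{2y-\kappa-\gamma+(\gamma-\kappa)_+}{2w},\qquad 0\le\kappa\le n-1,\qquad S_0=0 .
\end{equation}

\subsection{The degrees $n=3$ and $n=4$}

Let $n=3$. By \eqref{eq:gmax} we have $g<0.43$, so $\gamma=0.43$. Two steps of \eqref{eq:S} give $S_2\ge0.9g+0.05>g$, a contradiction.

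Let $n=4$. Now \eqref{eq:gmax} gives $g<0.65$, and \eqref{eq:S} gives
\[
g\ge S_2\ge0.659g+0.205-0.145\gamma,\qquad g\ge S_3\ge1.137g+0.129-0.33\gamma .
\]
If $\gamma=0.51$, the first relation forces $g>0.38$ and the second $g<0.29$. If $\gamma=g$, the second forces $g>0.66$. Both cases are impossible.

\subsection{The degrees $n\ge5$}

Put $C=(w+\gamma)/2-y$ and $\sigma_\kappa=S_\kappa-\kappa/2-C$. Then \eqref{eq:S} becomes $\sigma_{\kappa+1}\ge r\sigma_\kappa+(\gamma-\kappa)_+/(2w)$, with $\sigma_0=-C$. Hence for integers $m$ with $\gamma\le m\le n$,
\begin{equation}\label{eq:m}
g\ge S_m\ge\frac m2-(r^m-1)C+r^mJ,\qquad J=\frac1{2(w+1)}\sum_{i\ge0}r^{-i}(\gamma-i)_+ .
\end{equation}
The terms of the sum are at least $\varphi(i)$, where $\varphi(t)=(1-t/(w+1))(\gamma-t)_+$. As $\varphi$ is convex and $\gamma\le0.22n$, the sum is at least $\varphi(0)/2+\int_0^\gamma\varphi\ge\gamma/2+0.45\gamma^2$. Thus
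\begin{equation}\label{eq:J}
4J\ge\frac{\gamma(0.9\gamma+1)}{w+1}.
\end{equation}

Let $E\in\{2,5/2\}$, and write $E=(1-\lambda)r^m+\lambda r^{m+1}$ with an integer $m$ and $0\le\lambda<1$. Since $w\ge4.25$, we have $w+0.48\le1/\log r\le w+1/2$. This shows $\gamma\le m\le n-1$. The elementary inequality $\log(1-\lambda+\lambda r)\le\lambda\log r+(\log r)^2/8$ gives $m+\lambda\ge(w+0.48)\log E-0.027$. Averaging \eqref{eq:m} for $m$ and $m+1$ with weights $1-\lambda$ and $\lambda$, we get
\begin{equation}\label{eq:E}
2g\ge(w+0.48)\log E-0.027-(E-1)(w+\gamma-2g-2\omega)+2EJ .
\end{equation}

Suppose first that $\gamma=\gamma_n$, and take $E=2$. Then $g$ cancels in \eqref{eq:E}, and \eqref{eq:J} gives $4J\ge0.0171n+0.142$. So
\begin{align*}
0.945n+0.25=w+\gamma&\ge(0.5683n+0.409)+(0.36n-0.3)+(0.0171n+0.142)\\
&=0.9454n+0.251,
\end{align*}
which is false.

Suppose now that $\gamma=g$, and take $E=5/2$. Then \eqref{eq:J} and \eqref{eq:E} give
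\[
\frac g2-\frac{9g^2}{8(w+1)}\ge0.061n-0.126+\frac{5g}{4(w+1)} .
\]
The left side is at most $(w+1)/18<0.046n+0.064$. Since $g\ge\gamma_n\ge(w+1)/8$, the right side is at least $0.061n+0.03$. This is impossible for $n\ge5$.

So \eqref{eq:ass} is false for every $n\ge3$, and Theorem~\ref{main} is proved.

\section{Final comments}

We do not decide whether $\ws\ge n$ for all transcendental real $\xi$, the question studied in~\cite{buteu,source}. For $n=3$ our bound also stays below Tsishchanka's bound for $w_3^{\ast}(\xi)$.

The constant $0.82$ was chosen so that \S~\ref{deduce} can be checked by hand, and we do not claim that it is the best consequence of Theorem~\ref{key}. However, even \eqref{eq:rec} with $\gamma=0$ would only lead to the factor $2/(3-\log2)=0.866\ldots$ for large $n$. A bound of the form $(1-o(1))n$ would therefore need further ideas.

\end{document}
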